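\documentclass[conference]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb,cite}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\negl}{\mathrm{negl}}

\title{Reed--Muller Codes Achieve Capacity on the Binary Erasure Channel with a Polynomial Gap at Every Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Reed--Muller code of any order and of large dimension $K$ can be block-MAP decoded on the binary erasure channel once the expected number of unerased bits is $K+K^{1-\gamma}$, where $\gamma>0$ is an absolute constant. In particular, these codes have a finite scaling exponent. The proof has four steps: (i) where the EXIT function is not steep, the decoded positions inside a small affine subspace are almost independent; (ii) once a few coefficients are fixed, the code splits into shorter Reed--Muller codes on such subspaces; (iii) comparing codewords that share these coefficients contradicts (i), unless the EXIT function is polynomially close to $0$ or $1$; and (iv) the Area Theorem turns the resulting steepness into a bound on the gap to capacity.
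\end{abstract}

\begin{IEEEkeywords}
RM codes, BEC, MAP decoding, gap to capacity, scaling exponent, EXIT function
\end{IEEEkeywords}

\section{Introduction}

Reed--Muller (RM) codes of any fixed rate $R\in(0,1)$ achieve the capacity of the binary erasure channel (BEC). Kudekar, Mondelli, \c{S}a\c{s}o\u{g}lu and Urbanke \cite{KMSU} and Kumar and Pfister \cite{KP} proved this for bit-MAP decoding. It was later extended to block-MAP decoding \cite{KKMPSU} and to all binary memoryless symmetric channels \cite{RP,AS}.

Two questions about the BEC remained. The first is the size of the gap to capacity. The threshold theorems used in these proofs \cite{FK,BK} give a gap that is inverse polylogarithmic in the length $N$, whereas polar codes have a gap $N^{-\gamma}$ \cite{GX,HAU}. Hassani \emph{et al.}\ \cite{HKOPU} showed that the block error probability of RM codes has a transition of width $N^{-1/2+o(1)}$, but their argument does not locate the transition. A polynomial gap is Conjecture~14 of B{\l}asiok, Lou, Rosen and Sudan \cite{BLRS}. The second question, studied by Abbe, Shpilka and Wigderson \cite{ASW}, concerns rates tending to $0$ or $1$, where the gap must be small relative to $R$ or $1-R$. For order $r$ and length $2^n$, this was known for $r\le cn$ \cite{SS} and $r\ge(1-c)n$ \cite{BHSS}, with $c$ a small constant, but not for all orders.

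In this paper we prove the conjectured polynomial gap. We also show that the relative gap vanishes polynomially for all orders: under block-MAP decoding at low rates, and under bit-MAP decoding at high rates. We do not obtain the optimal exponent. The EXIT framework is that of \cite{KMSU,KP}, and restricting an RM code to subspaces is central to \cite{RP,AS}. The passage from bit to block errors follows the idea of Pfister, Sprumont and Z\'emor \cite{PSZ}.

\section{Main Result}

The code $\C=\mathrm{RM}(n,r)$ consists of the evaluations on $\Omega=\F_2^n$ of the polynomials of degree at most $r$. It has length $N=2^n$, dimension $K=\sum_{i\le r}\binom ni$, rate $R=K/N$ and minimum distance $2^{n-r}$. Its dual is $\mathrm{RM}(n,n-r-1)$, and it is invariant under the affine group of $\Omega$, which is $2$-transitive. We identify a word with its support. Entropies are in nats, and $c$ denotes positive absolute constants.

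\begin{theorem}[Polynomial Gap to Capacity]\label{th:block}
There are absolute constants $\gamma>0$ and $K_0$ with the following property. If an RM code of dimension $K\ge K_0$ is used on the BEC$(\epsilon)$ and
\[
N(1-\epsilon)\ge K+K^{1-\gamma},
\]
then block-MAP decoding fails with probability at most $\exp(-K^{1/3})$.
\end{theorem}

In particular, a gap $1-\epsilon-R\ge N^{-\gamma}$ suffices at every rate. We derive Theorem~\ref{th:block} from a statement that treats low and high rates symmetrically.

\begin{theorem}[Equivocation at Capacity]\label{th:rank}
There is an absolute constant $\gamma_0>0$ such that, if $X$ is a uniform codeword of any RM code and $Y$ is its image under the BEC$(1-R)$, then
\[
H(X\mid Y)=O\bigl(\min(K,N-K)^{1-\gamma_0}\bigr).
\]
\end{theorem}

It is convenient to work with the received positions rather than the erased ones.

\begin{definition}[Closure and EXIT Function]
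For $A\subseteq\Omega$, let $\C[A]$ be the subcode that vanishes on $A$, and let $\cl(A)$ be the set of common zeros of $\C[A]$. This is the set of positions that can be decoded from $A$. A \emph{$p$-set} contains each position independently with probability $p$. For a $p$-set $A$ put
\[
u(p)=\prob\bigl(x\notin\cl(A\setminus\{x\})\bigr),\qquad h(\epsilon)=u(1-\epsilon).
\]
The EXIT function $h$ does not depend on $x$. We write $\Delta=\int_R^1u$ and $J=1+|u'(p)|$.
\end{definition}

\begin{lemma}[Known Properties of the EXIT Function]\label{lem:exit}
\leavevmode
\begin{enumerate}
\item[(a)] For a $p$-set $A$, $\E\dim\C[A]=N\int_p^1u$. In particular $\int_0^1u=R$ (Area Theorem).
\item[(b)] The dual code has $u^\perp(p)=1-u(1-p)$.
\item[(c)] If $n\to\infty$ and $R$ has a limit in $(0,1)$, then $\Delta\to0$.
\item[(d)] If $n\ge2$, $0\le r<n$ and $0<\epsilon\le1/2$, then
\[
\frac{d}{d\epsilon}\ln\frac{h(\epsilon)}{1-h(\epsilon)}\ge\frac{cn}{\epsilon\ln(2/\epsilon)}.
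\]
\end{enumerate}
\end{lemma}

Parts (a) and (b) can be found in \cite{KKMPSU}, and (c) is the theorem of \cite{KMSU,KP}. Part (d) is Talagrand's inequality \cite{Tal94}, in the form \cite[Theorem~1.4]{Ros}, applied to the symmetric monotone set that encodes $h$. By (a) and (b), $\Delta=\int_0^R(1-u)$, and a code and its dual have the same $\Delta$. The equivocation in Theorem~\ref{th:rank} equals $N\Delta\ln2$.

The next bound is due to Samorodnitsky; see \cite{HSS}. We include a short proof.

\begin{lemma}[Weight Enumerator]\label{lem:weight}
For $0\le\vartheta\le1$ and $\epsilon=\log_2(1+\vartheta)$,
\[
\log_2\sum_{Q\in\C}\vartheta^{|Q|}\le N\int_0^\epsilon h .
\]
\end{lemma}
\begin{IEEEproof}
Give each position its own weight $\vartheta_x\in[0,1]$, and write the sum as $W=W_0+\vartheta_xW_1$. A product of such weights has nonnegative Fourier coefficients, so a coset contributes at most as much as the subcode: $W_1\le W_0$. By concavity, $1+\vartheta z\le(1+z)^\epsilon$ on $[0,1]$. Hence $W\le W_0^{1-\epsilon}(W_0+W_1)^\epsilon$ when $\vartheta_x=\vartheta$. Applying this at every position gives $\log_2W\le\E\dim\C[A]$ for a $(1-\epsilon)$-set $A$.
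\end{IEEEproof}

We use two tail estimates. By Hoeffding's inequality, a sum of $k$ binary samples, drawn with or without replacement, deviates from its mean by $v$ or more in a given direction with probability at most $e^{-2v^2/k}$. Conversely, let $\Bin(k)$ be a sum of $k$ fair bits. For $0\le v=o(k)$, Stirling's formula applied to $\sqrt k$ consecutive terms gives
\begin{equation}\label{eq:bin}
\prob(\Bin(k)>k/2+v)\ge c\,e^{-(2+o(1))(v+2\sqrt k)^2/k}.
\end{equation}

We now show that a small slope forces the decoded positions to be almost independent on small subspaces. The statement covers two correlated erasure patterns, because we will need both.

\begin{definition}[Coupled Patterns]
Let $S_0,\dots,S_3$ be independent, with $S_i$ a $p_i$-set, and suppose that
\[
A_1=S_0\cup S_1\cup S_2,\qquad A_2=S_0\cup S_1\cup S_3
\]
are $p$-sets, $0<p<1$. Let $\omega_{ij}$ indicate $j\in S_i$. Let $\xi_x\in\{0,1\}^3$ record whether $x$ lies in $S_0$, in $\cl(A_1)$ and in $\cl(A_2)$.
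\end{definition}

\begin{lemma}[Decoded Positions Are Almost Independent]\label{lem:indep}
For every affine subspace $B\subseteq\Omega$,
\[
\sum_{x\in B}H(\xi_x)-H(\xi_B)=O(\kappa|B|),
\]
where $\kappa=\bigl(\frac{pJ}{1-p}\bigr)^{1/2}\bigl(\frac{|B|}{pN}\bigr)^{1/6}$.
\end{lemma}
\begin{IEEEproof}
Put $\Gamma^0_j=\{j\}$ and $\Gamma^l_j=\cl(A_l\cup\{j\})\setminus\cl(A_l)$ for $l=1,2$. Switching $\omega_{ij}$ from $0$ to $1$ can change $\xi_x$ only if $x\in\bigcup_l\Gamma^l_j$. For $l\ge1$, we have $x\in\Gamma^l_j$ exactly when the bits $x$ and $j$ are the same nonzero functional on $\C[A_l]$. So for each $l$ the nonempty sets $\Gamma^l_j$ are the classes of an equivalence relation on a subset of $\Omega$. Russo's formula for $\prob(x\notin\cl(A_l))=(1-p)u(p)$ gives $\E|\Gamma^l_x|\le J$.

Fix $x\in B$. Let $f$ be a function of $\xi_x$ and $F$ a function of $\xi_{B\setminus\{x\}}$, both with values in $[0,1]$. Their covariance is unchanged if we move $(x,B)$ by a uniformly random affine automorphism. After doing so, $x$ is uniform, and given $x$, any other point lies in $B$ with probability at most $|B|/N$.

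Let $D_{ij}$ be the discrete derivative in $\omega_{ij}$. Let $\omega^\rho$ keep each bit of $\omega$ with probability $\rho$ and resample it otherwise. Expanding in the orthonormal product basis shows that $\operatorname{Cov}(f,F)$ equals
\[
\int_0^1\sum_{i,j}p_i(1-p_i)\,\E\bigl[D_{ij}f(\omega)\,D_{ij}F(\omega^\rho)\bigr]d\rho .
\]
Neither derivative depends on $\omega_{ij}$, so we may replace $1-p_i$ by the indicator of $\omega_{ij}=0$ inside the expectation. With $d_{ij}=\E[D_{ij}F(\omega^\rho)\mid\omega,x,B]$, this gives
\[
|\operatorname{Cov}(f,F)|\le\sum_{i,l}\int_0^1p_i\,\E\sum_{j\in\Gamma^l_x}|d_{ij}|\,d\rho .
\]
As in Margulis-type arguments \cite{Tal93}, we split according to whether $|\Gamma^l_x|$ exceeds a threshold $s$.

Given $\omega$, the bits $\omega^\rho_{ij}$ are independent, with variances at least $(1-\rho)p_i(1-p_i)$. Bessel's inequality gives $(1-\rho)p_i(1-p_i)\sum_jd_{ij}^2\le1$. Also $\sqrt{|\Gamma^l_x|}\le|\Gamma^l_x|/\sqrt s$ for a class larger than $s$. By Cauchy--Schwarz, these classes contribute $O\bigl(J\sqrt{p/(s(1-p))}\bigr)$.

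For the other classes, fix $i,j,\omega$ and $\omega^\rho$. The probability that $x$ lies with $j$ in a class of size at most $s$ is at most $s/N$. Given $x$, we can have $D_{ij}F(\omega^\rho)\ne0$ only if $B\setminus\{x\}$ meets $\bigcup_{l'}\Gamma^{l'}_j$, evaluated at $\omega^\rho$ with the bit $(i,j)$ set to $0$. This has probability at most $|B|/N$ times the size of the union, whose mean is at most $3J/(1-p)$. Summing over $j$, these classes contribute $O\bigl(psJ|B|/((1-p)N)\bigr)$.

The choice $s=p^{-1}(pN/|B|)^{2/3}$ gives $|\operatorname{Cov}(f,F)|=O(\kappa^2)$ for all $f$ and $F$. Hence the law of $\xi_x$ given $\xi_{B\setminus\{x\}}$ is at expected $\ell^1$ distance $O(\kappa^2)$ from the law of $\xi_x$. Entropy on eight letters is H\"older continuous with exponent $1/2$, so $I(\xi_x;\xi_{B\setminus\{x\}})=O(\kappa)$. The chain rule completes the proof.
\end{IEEEproof}

Next we describe how the code splits along subspaces.

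\begin{definition}[Blocks and Syndrome]
Given $n=k+t$ and an integer $r_0$, the \emph{blocks} are the sets $B=\F_2^k\times\{y\}$, $y\in\F_2^t$, and the \emph{inner code} is $\D=\mathrm{RM}(k,r_0)$. Let $M$ be the number of monomials of degree at most $r$ whose degree in the first $k$ variables exceeds $r_0$. The \emph{syndrome} $\sigma(Z)$ of a codeword $Z$ lists its coefficients on these $M$ monomials. For a tuple of codewords it is taken componentwise.
\end{definition}

Let $Z$ be a random tuple of codewords that vanish on $S_0$, and put $\Theta=(S_0,\sigma(Z))$. A \emph{replica} $(\omega',Z')$ is a copy of $(\omega,Z)$ that is conditionally independent of it given $\Theta$. Since $\sigma(Z+Z')=0$, every component of $Z+Z'$ restricts on every block $B$ to a word of $\D[S_0\cap B]$. This will give upper bounds on $H(Z\mid\Theta)$. The next lemma gives a lower bound.

\begin{lemma}[Vanishing Requires Entropy]\label{lem:info}
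Let $Z$ have $m$ components. For each $x$, let $F_{x,1},F_{x,2},\dots$ be disjoint events determined by $\omega_x=(\omega_{ix})_i$. Suppose that $F_{x,i}$ implies $x\notin S_0$ and $Z_x\in\Sigma_i$. Then
\[
\sum_{x,i}\prob(F_{x,i})\ln\frac1{\prob(Z_x\in\Sigma_i\mid x\notin S_0)}\le mM+H(Z\mid\Theta).
\]
\end{lemma}
\begin{IEEEproof}
The right side is at least $H(Z\mid S_0)\ge I(\omega;Z\mid S_0)$. The $\omega_x$ are independent, so this is at least $\sum_xI(\omega_x;Z_x\mid\omega_{0x})$. Write each term as an expected divergence. A law supported on $\Sigma$ has divergence at least $\ln(1/\nu(\Sigma))$ from any law $\nu$.
\end{IEEEproof}

From now on we consider sequences of codes, each with a chosen point $p$, and we write $u=u(p)$ and $\theta=u(1-u)\le1/4$. A quantity is \emph{negligible}, written $\negl$, if for every fixed $j$ it is eventually at most $\theta^j$ in absolute value. Sums and fixed positive powers of negligible quantities are negligible, and so are their products with $\theta^{-O(1)}$. We first exclude a small slope when $u$ is small.

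\begin{lemma}[The Tail Is Steep]\label{lem:tail}
No sequence satisfies all of $u\to0$, $u\ge N^{-o(1)}$, $J\le N^{o(1)}$, $\min(p,1-p,R)\ge u^{O(1)}$ and $1-p\le2(1-R)$.
\end{lemma}
\begin{IEEEproof}
Suppose one does. Put $\ell=\ln(1/u)$, so that $\ell\to\infty$ and $\ell=o(n)$. Choose
\begin{gather*}
t=\lceil\sqrt{n(\ell+\ln J)}\rceil=o(n),\qquad d=\ell^{1/2}(tn)^{1/4},\\
r_0=\lceil r-t/2+d\rceil .
\end{gather*}
Then $\kappa$ is negligible, and so is
\[
M/N\le\prob(\Bin(t)\le t/2-d)\le e^{-2\ell\sqrt{n/t}}.
\]

\emph{The inner code.} Both $R$ and $1-R$ are at least $u^{O(1)}$, so $|r-n/2|=O(\sqrt{n\ell})$ by Hoeffding's inequality. Also $d=o(\sqrt{n\ell})$, and so $0\le r_0<k$. Let $w=\max(r-n/2,0)$. By \eqref{eq:bin} with $v=w+d+1$,
\[
1-R_\D\ge e^{-2w^2/n-o(\ell)}\ge(1-R)u^{o(1)}.
\]
Put $\epsilon_1=(1-R_\D)/2$ and $\epsilon_2=\epsilon_1u^{1/4}$. The Area Theorem gives $2\epsilon_1\le\epsilon_1+1-h_\D(\epsilon_1)$, so $1-h_\D(\epsilon_1)\ge\epsilon_1\ge N^{-o(1)}$. On $[\epsilon_2,\epsilon_1]$ we have $\ln(2/\epsilon)=O(\ell)$. Integrating Lemma~\ref{lem:exit}(d) over this interval gives $h_\D(\epsilon_2)\le N^{-\Omega(1)}$.

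Now let $\vartheta=3(1-p)u^{1/3}\le6(1-R)u^{1/3}$. Eventually $\log_2(1+\vartheta)\le\epsilon_2$, so by Lemma~\ref{lem:weight},
\begin{equation}\label{eq:enum}
\ln\sum_{Q\in\D}\vartheta^{|Q|}=\negl\cdot|B|.
\end{equation}

\emph{Inner codewords mostly avoid the undecoded set.} Take $p_0=p^2$ and $p_2=p_3=0$, and write $A=A_1$ and $U=\Omega\setminus\cl(A)$. On a block $B$ define
\[
\Phi=\max_{Q\in\D[S_0\cap B]}\ell\,\bigl(|Q\cap U|-|Q|/3\bigr).
\]
If the $\xi_x$ were independent with their true marginals, then $\E e^\Phi$ would be at most $\sum_{Q\in\D}\vartheta^{|Q|}$. Indeed, each $x\in Q$ would contribute a factor of at most
\[
u^{1/3}\bigl(\prob(x\notin S_0)+u^{-1}\prob(x\in U)\bigr)\le\vartheta .
\]
By Lemma~\ref{lem:indep}, the true law of $\xi_B$ has divergence $O(\kappa|B|)$ from this product law. The variational formula for divergence and \eqref{eq:enum} now give $\E\Phi=\negl\cdot|B|$.

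\emph{The contradiction.} Let $Z$ be uniform in $\C[A]$, take a replica, and put $Q=Z+Z'$. Then $Q\subseteq U\cup U'$, so on each block
\[
|Q\cap B|\le\tfrac23|Q\cap B|+(\Phi+\Phi')/\ell .
\]
Thus $\E|Q|=\negl\cdot N$. By Fano's inequality,
\[
H(Z\mid\Theta)\le\sum_xH(Z_x\mid Z'_x)=\negl\cdot N.
\]
On the other hand, the event $x\in A\setminus S_0$ has probability $p(1-p)$ and forces $Z_x=0$, while $\prob(Z_x=1)=(1-p)u/2$. Lemma~\ref{lem:info} gives $p(1-p)^2u/2\le\negl$, which is false.
\end{IEEEproof}

For the other values of $u$ we use many codewords and many replicas. The argument shows that the reciprocal of a certain density is an integer. The second erasure pattern lets us vary that density continuously.

\begin{lemma}[The Bulk Is Steep]\label{lem:bulk}
Let $p\le3/4$ and $0\le p_0<p$, and put $\eta=(p-p_0)/(1-p_0)$. Let $T$ be a random set, independent of everything else, with $\prob(x\in T)\le\eta$ for all $x$. Then no choice of blocks and inner code makes all of the following negligible:
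\[
\eta,\quad\kappa,\quad\frac M{\eta N},\quad\frac{\E\dim\C[S_0\cup T]}{\eta N},\quad\frac{\E\dim\D[S_0\cap B]}{|B|}.
\]
\end{lemma}
\begin{IEEEproof}
Suppose that their maximum $\zeta$ is negligible. Put $m=\lceil\frac1{100}\log_2(1/\zeta)\rceil$ and $L=2^{8m}$. Then $2^{-m}$ and $m^3L\zeta$ are negligible. Write $\prob_*$ and $\E_*$ for probability and expectation with $x$ uniform in $\Omega$, conditioned on $x\notin S_0$. Note that $\prob(x\notin S_0)\ge1/4$.

\emph{The coupling.} For $\lambda\in[0,1]$, take $p_2=p_3=\lambda\eta$ and $p_1=(1-\lambda)\eta/(1-\lambda\eta)$. Then $A_1$ and $A_2$ are $p$-sets. Put $G=\cl(A_1)\cap\cl(A_2)$ and
\[
q=\prob_*(x\in\cl(A_1)),\qquad g=\prob_*(x\in G)\le q.
\]
Since $1-q=(1-\eta)u$, both $q$ and $1-q$ are at least $\theta/2$.

Choose $g^*$ such that $1/g^*$ lies in $[1/q,\,1/q+(1-q)/2]$, at distance at least $(1-q)/4$ from every integer. Then $g^*/q^2\ge2/(1+q)$. The number $g$ is continuous in $\lambda$ and equals $q\ge g^*$ at $\lambda=0$. Fix $\lambda$ with $g=g^*$ if there is one, and otherwise fix $\lambda=1$. In both cases $g\ge g^*$, so
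\begin{equation}\label{eq:margin}
\ln(g/q^2)\ge(1-q)/2 .
\end{equation}

Given $\omega$, let $Z$ consist of $m$ uniform words of $\C[A_1]$ and $m$ uniform words of $\C[A_2]$, all independent. Let $\pi$ be the law of $Z_x\in\F_2^{2m}$ given $\Theta$ and $x$, and let $a=\prob(x\in G\mid\Theta,x)$. If $x\in G$, then $Z_x=0$. Given $\omega$ with $x\notin G$, this happens with probability at most $2^{-m}$. Hence
\begin{equation}\label{eq:a}
\E_*a=g,\qquad a\le\pi(0),\qquad\E_*[\pi(0)-a]\le2^{-m}.
\end{equation}

\emph{A lower bound on $H(\pi)$.} We apply Lemma~\ref{lem:info} to three events. The event $x\in A_1\cap A_2$ has $\prob_*$-probability at least $(1-\lambda)\eta$. It forces $Z_x=0$, which has $\prob_*$-probability at most $g+2^{-m}$. The events $x\in A_1\setminus A_2$ and $x\in A_2\setminus A_1$ each have $\prob_*$-probability $\lambda\eta(1-\eta)$. Each forces the corresponding half of $Z_x$ to vanish, which has $\prob_*$-probability at most $q+2^{-m}$. Therefore
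\[
\frac{H(Z\mid\Theta)}{(1-p_0)\eta N}\ge(1-\lambda)\ln\frac1g+2\lambda\ln\frac1q-\negl .
\]
The values of $Z$ on $T$ determine each component up to $\C[S_0\cup T]$. Since $T$ is independent of $(Z,\Theta)$,
\begin{align*}
H(Z\mid\Theta)&\le\eta\sum_xH(Z_x\mid\Theta)+2m\zeta\eta N\\
&=(1-p_0)\eta N\,\bigl(\E_*H(\pi)+\negl\bigr).
\end{align*}
Together these give
\begin{equation}\label{eq:lower}
\E_*H(\pi)\ge\ln\frac1g+\lambda\ln\frac g{q^2}-\negl .
\end{equation}

\emph{Differences of replicas do not predict $G$.} Take $L$ conditionally independent replicas $Z^{(1)},\dots,Z^{(L)}$. On a block $B$, let $W$ be the list of restrictions of $Z+Z^{(j)}$, $j\le L$. It consists of $2mL$ words of $\D[S_0\cap B]$, so $H(W\mid S_0\cap B)\le2mL\zeta|B|$. We have
\begin{gather*}
\sum_{x\in B}H(\xi_x\mid W,\omega_{0x})\ge H(\xi_B\mid S_0\cap B)-H(W\mid S_0\cap B),\\
H(\xi_B\mid S_0\cap B)\ge\sum_{x\in B}H(\xi_x\mid\omega_{0x})-O(\kappa|B|),
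\end{gather*}
where the second line is Lemma~\ref{lem:indep}. Hence
\begin{equation}\label{eq:decouple}
\sum_{x\in B}I(\xi_x;W\mid\omega_{0x})=O(mL\zeta|B|).
\end{equation}

Put $V=\pi(Z_x)$, and let $\hat V$ be the fraction of $j\le L$ with $Z^{(j)}_x=Z_x$. Then $\hat V$ is a function of $x$ and the list $W$ of its block, and $\E_*|\hat V-V|\le L^{-1/2}$. Let $\phi:[0,1]\to[0,3m]$ be $2^{3m}$-Lipschitz. By \eqref{eq:decouple} and Pinsker's inequality,
\[
\bigl|\E_*[(1_{x\in G}-g)\phi(V)]\bigr|\le2^{3m}L^{-1/2}+O\bigl(m\sqrt{mL\zeta}\bigr),
\]
which is negligible. Since $V=\pi(0)$ when $x\in G$, we obtain
\begin{equation}\label{eq:key}
\E_*\phi(V)=\frac1g\,\E_*\bigl[a\,\phi(\pi(0))\bigr]+\negl .
\end{equation}

\emph{The contradiction.} First take $\phi(z)=-\ln\max(z,2^{-3m})$. As $\pi$ has at most $2^{2m}$ atoms,
\[
\E_*H(\pi)=\E_*\ln(1/V)\le\E_*\phi(V)+2^{-m}.
\]
We have $\phi(\pi(0))\le\ln(1/a)$, and $a\ln(1/a)$ has second derivative at most $-1$. So \eqref{eq:a} and \eqref{eq:key} give
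\[
\E_*H(\pi)\le\ln\frac1g-\frac1{2g}\E_*(a-g)^2+\negl .
\]
Comparing this with \eqref{eq:lower} and \eqref{eq:margin} shows that $\lambda$ and $\E_*(a-g)^2$ are both negligible. In particular $\lambda\ne1$, so $g=g^*$. By \eqref{eq:a}, $\E_*|\pi(0)-g|$ is also negligible.

Now take $\phi(z)=|z-g|$ in \eqref{eq:key}. It follows that $\E_*|V-g|$ is negligible. Hence some probability vector $\pi$ has
\[
\delta:=\sum_v\pi(v)\,|\pi(v)-g|=\negl .
\]
Let $j$ be the number of its atoms of mass at least $g/2$. These atoms satisfy $\sum|\pi(v)-g|\le2\delta/g$, and the other atoms have total mass at most $2\delta/g$. Thus $|1/g-j|\le4\delta/g^2$ is negligible. This contradicts the choice of $g^*$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{th:rank}]
By duality we may assume $R\le1/2$. We always have $\Delta\le R$. If the theorem is false, there is therefore a sequence of codes with $K\to\infty$ and $\Delta/R\ge K^{-o(1)}$.

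Put $\bar p=R+\Delta/2\le3R/2$. By the mean value theorem, some $p\in[R,\bar p]$ has $|u'(p)|\le2/\Delta$. From $\Delta=\int_0^R(1-u)$ we get $1-u(p)\ge\Delta/R$. Taking a union of $j$ independent $\bar p$-sets shows that $u(p')\le u(\bar p)^j$ for $p'\ge j\bar p$. Hence
\[
\frac\Delta2\le\int_{\bar p}^1u\le\frac{\bar p\,u(\bar p)}{1-u(\bar p)},
\]
and so $u(p)\ge u(\bar p)\ge\Delta/(4R)$. In summary,
\[
R\le p\le3R/2,\qquad\theta\ge K^{-o(1)},\qquad pJ\le K^{o(1)}.
\]
After passing to a subsequence, one of three cases holds.

\emph{Case 1: $R$ is negligible.} Put $\beta=1/2-r/n\ge0$, and choose
\[
k=\lfloor\tfrac12\log_2K\rfloor,\qquad r_0=\lfloor k(1-\beta)/2\rfloor .
\]
Then $\kappa\le K^{-1/12+o(1)}$ is negligible. For a uniform monomial of a given degree at most $r$, the degree in the first $k$ variables is hypergeometric with mean at most $k(1/2-\beta)$. Hoeffding's inequality thus bounds both $M/K$ and $R_\D$ by $e^{-\beta^2k/2}$.

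This bound is negligible. If $\beta$ stays away from $0$, it is $K^{-\Omega(1)}$. If $\beta\to0$, then \eqref{eq:bin} gives $\ln(1/R)=O(\beta^2n+1)=o(n)$. Hence $k\ge n/3$, and the bound is $O(R^c)$.

Take $p_0=0$, so that $\eta=p$. Let $T$ be a uniformly random translate of an information set of $\C$. Then $\prob(x\in T)=R\le\eta$ and $\C[T]=\{0\}$. This contradicts Lemma~\ref{lem:bulk}.

\emph{Case 2: $R\ge\theta^{O(1)}$ and $\theta$ stays away from $0$.} Here negligible means $o(1)$, and we may assume that $R$ has a positive limit. Choose
\[
t=\lceil\sqrt{n\ln(2J)}\rceil=o(n),\qquad r_0=\lceil r-t/2+(tn)^{1/4}\rceil .
\]
Then $\kappa\to0$ and $M/N\le e^{-2\sqrt{n/t}}\to0$. The central limit theorem gives $R_\D-R\to0$. By Lemma~\ref{lem:exit}(c), $\Delta\to0$ and $\Delta_\D\to0$.

Choose $p_0$ so that $\eta=\sqrt{\Delta+M/N}$, and let $T$ be an $\eta$-set. Then $S_0\cup T$ is a $p$-set, so $\E\dim\C[S_0\cup T]\le\Delta N\le\eta^2N$. Also $M\le\eta^2N$, and
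\[
\E\dim\D[S_0\cap B]\le(|R_\D-p_0|+\Delta_\D)|B|=o(|B|).
\]
This again contradicts Lemma~\ref{lem:bulk}.

\emph{Case 3: $R\ge\theta^{O(1)}$, and $u\to0$ or $u\to1$.} Then $R\ge K^{-o(1)}$, so $K=N^{1-o(1)}$ and $J\le N^{o(1)}$. If $u\to0$, this contradicts Lemma~\ref{lem:tail}. If $u\to1$, it contradicts the same lemma applied to the dual code at the point $1-p$.
\end{IEEEproof}

To pass to block errors we need subcodes to have large supports. The exact minimum supports were found by Wei \cite{Wei}; the following estimate is enough here.

\begin{lemma}[Supports of Subcodes]\label{lem:support}
Let $0<z\le1$ and $\nu=\log_2(1+1/z)$. A subcode of $\mathrm{RM}(n,r)$ supported on $\mu N$ positions has dimension at most $\Psi(z)\mu^\nu$, where $\Psi(z)=z^{-r}(1+z)^n$.
\end{lemma}
\begin{IEEEproof}
We use induction on $n$, for all integers $r$. The case $n=0$ is immediate. Split $\Omega$ into two parallel hyperplanes, on which the support has densities $\mu_0\le\mu_1$. The restriction to the first lies in $\mathrm{RM}(n-1,r)$. Its kernel lies in $\mathrm{RM}(n-1,r-1)$ on the second. So the dimension is at most $z^{-r}(1+z)^{n-1}(\mu_0^\nu+z\mu_1^\nu)$. With $\mu_1=2\mu-\mu_0$, the last factor is convex in $\mu_0\in[0,\mu]$, and it equals $(1+z)\mu^\nu$ at both ends.
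\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{th:block}]
Assume $\gamma_0\le1/10$, and put $\alpha=\gamma_0/16$ and $\gamma=\alpha^2/4$. Let $K$ be large. We claim that some $z\le e^{-2\alpha}$ satisfies
\begin{equation}\label{eq:psi}
\Psi(z)\le K^{1+3\alpha^2},\qquad\text{and that}\quad2^r\le K^{1/2+\alpha}.
\end{equation}
If $r\le n/2$, then $K\ge4^r/2$. Take $z=z_0e^{-2\alpha}$ with $z_0=r/(n-r)$. Stirling's formula gives $\Psi(z_0)=O(\sqrt r\,K)$, and
\[
\Psi(z)/\Psi(z_0)\le e^{r(2\alpha-1+e^{-2\alpha})}\le e^{2\alpha^2r}.
\]
This proves \eqref{eq:psi}. If $r>n/2$, then $K\ge N/2$, and the hypothesis gives $1-R\ge N^{-\gamma}/2$. By Hoeffding's inequality, $2r-n\le\alpha n$. For $z=e^{-2\alpha}$ we get
\[
\Psi(z)=Ne^{\alpha(2r-n)}\cosh^n\alpha\le Ne^{3\alpha^2n/2},
\]
and \eqref{eq:psi} follows again.

In both cases $\nu\ge1+\alpha$. Consider a subcode of dimension $j$, $1\le j\le K^{1-8\alpha}$, whose support has density $\mu$. If $\mu\le K^{-4\alpha}$, Lemma~\ref{lem:support} gives $j\le\mu K^{1-\alpha^2}$. If $\mu>K^{-4\alpha}$, the same inequality is trivial. Using also the minimum distance,
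\[
\mu\ge\mu_j:=\max\bigl(\mu_0,\;jK^{\alpha^2-1}\bigr),\qquad\mu_0:=K^{-1/2-\alpha}.
\]

First reveal an $R$-set $A$. The rank $K-\dim\C[A]$ is a self-bounding function. It therefore falls $v$ below its mean with probability at most $e^{-v^2/(2K)}$ \cite[Theorem~6.12]{BLM}. By Theorem~\ref{th:rank}, we have $\dim\C[A]\le K^{1-8\alpha}$ except with probability $\exp(-K^{1-16\alpha}/8)$.

Then reveal each position at an independent exponential time of rate $1/N$. While the subcode vanishing on the revealed positions has dimension $j\ge1$, its dimension drops at rate at least $\mu_j$. The time $\tau$ needed to reach dimension $0$ therefore satisfies
\[
\E e^{\mu_0\tau/2}\le\prod_{j=1}^K\Bigl(1-\frac{\mu_0}{2\mu_j}\Bigr)^{-1}\le e^{\mu_0K^{1-\alpha^2}(1+\ln K)}.
\]
By Markov's inequality, $\tau>K^{1-\gamma}$ has probability at most $\exp(-K^{1/2-\alpha-\gamma}/3)$. The positions revealed by time $K^{1-\gamma}$ form a $p$-set with $p\le R+K^{1-\gamma}/N\le1-\epsilon$. The two failure probabilities add up to less than $\exp(-K^{1/3})$.
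\end{IEEEproof}

\section{Generalizations and Discussion}

Theorem~\ref{th:block} says that, for every degree $r$, a random set of about $K+K^{1-\gamma}$ points determines a polynomial of degree at most $r$ over $\F_2$. It also supplies the hypothesis of the conditional noisy $k$-XOR result in \cite{BLRS}.

At very high rates, the relevant scale is the redundancy $N-K$. Since $(p-R)u(p)\le\Delta$ for $p\ge R$, Theorem~\ref{th:rank} gives
\[
h(\epsilon)=O\bigl((N-K)^{-\gamma_0/2}\bigr)
\]
whenever $N\epsilon\le(N-K)-(N-K)^{1-\gamma_0/2}$. So all but a vanishing fraction of the erased bits are recovered, up to capacity in the relative sense. For block errors, Theorem~\ref{th:block} gives capacity in this sense only when $N-K$ is much larger than $N^{1-\gamma}$.

The main open question is the exponent. Fluctuations in the number of erasures force $\gamma\le1/2$, and one expects every $\gamma<1/2$ to work; see \cite{HKOPU}. Our argument does not give an explicit $\gamma$, and it cannot approach $1/2$ as it stands. At constant rate the syndrome is short only when the blocks have codimension $t\ll n$, while Lemma~\ref{lem:indep} needs $J\ll2^{t/3}$.

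Lemma~\ref{lem:indep} uses only linearity and $2$-transitivity. The splitting into blocks is specific to RM codes, so the proof does not cover extended BCH codes. An extension to other symmetric channels would need a replacement for the equivalence classes $\Gamma^l_j$, which are particular to erasures.

\begin{thebibliography}{99}
\bibitem{KMSU} S.~Kudekar, M.~Mondelli, E.~\c{S}a\c{s}o\u{g}lu, and R.~Urbanke, ``Reed-Muller codes achieve capacity on the binary erasure channel under MAP decoding,'' arXiv:1505.05831, 2015.
\bibitem{KP} S.~Kumar and H.~D. Pfister, ``Reed-Muller codes achieve capacity on erasure channels,'' arXiv:1505.05123, 2015.
\bibitem{KKMPSU} S.~Kudekar, S.~Kumar, M.~Mondelli, H.~D. Pfister, E.~\c{S}a\c{s}o\u{g}lu, and R.~Urbanke, ``Reed--Muller codes achieve capacity on erasure channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~63, pp.~4298--4316, 2017.
\bibitem{RP} G.~Reeves and H.~D. Pfister, ``Reed--Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity,'' \emph{IEEE Trans. Inf. Theory}, vol.~70, 2024.
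\bibitem{AS} E.~Abbe and C.~Sandon, ``A proof that Reed-Muller codes achieve Shannon capacity on symmetric channels,'' in \emph{Proc. FOCS}, 2023.
\bibitem{FK} E.~Friedgut and G.~Kalai, ``Every monotone graph property has a sharp threshold,'' \emph{Proc. Amer. Math. Soc.}, vol.~124, 1996.
\bibitem{BK} J.~Bourgain and G.~Kalai, ``Influences of variables and threshold intervals under group symmetries,'' \emph{Geom. Funct. Anal.}, vol.~7, 1997.
\bibitem{GX} V.~Guruswami and P.~Xia, ``Polar codes: Speed of polarization and polynomial gap to capacity,'' \emph{IEEE Trans. Inf. Theory}, vol.~61, 2015.
\bibitem{HAU} S.~H. Hassani, K.~Alishahi, and R.~Urbanke, ``Finite-length scaling for polar codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, 2014.
\bibitem{HKOPU} H.~Hassani, S.~Kudekar, O.~Ordentlich, Y.~Polyanskiy, and R.~Urbanke, ``Almost optimal scaling of Reed-Muller codes on BEC and BSC channels,'' arXiv:1801.09481, 2018.
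\bibitem{BLRS} J.~B{\l}asiok, P.~Lou, A.~Rosen, and M.~Sudan, ``Expanders meet Reed-Muller: Easy instances of noisy $k$-XOR,'' arXiv:2604.04188, 2026.
\bibitem{ASW} E.~Abbe, A.~Shpilka, and A.~Wigderson, ``Reed-Muller codes for random erasures and errors,'' arXiv:1411.4590, 2014.
\bibitem{SS} O.~Sberlo and A.~Shpilka, ``On the performance of Reed-Muller codes with respect to random errors and erasures,'' arXiv:1811.12447, 2018.
\bibitem{BHSS} S.~Bhandari, P.~Harsha, R.~Saptharishi, and S.~Srinivasan, ``Vanishing spaces of random sets and applications to Reed-Muller codes,'' ECCC TR22-075, 2022.
\bibitem{PSZ} H.~D. Pfister, O.~Sprumont, and G.~Z\'emor, ``From bit to block: Decoding on erasure channels,'' arXiv:2501.05748, 2025.
\bibitem{Tal94} M.~Talagrand, ``On Russo's approximate zero-one law,'' \emph{Ann. Probab.}, vol.~22, pp.~1576--1587, 1994.
\bibitem{Ros} R.~Rossignol, ``Threshold for monotone symmetric properties through a logarithmic Sobolev inequality,'' \emph{Ann. Probab.}, vol.~34, 2006.
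\bibitem{HSS} J.~H\k{a}z{\l}a, A.~Samorodnitsky, and O.~Sberlo, ``On codes decoding a constant fraction of errors on the BSC,'' in \emph{Proc. STOC}, 2021.
\bibitem{Tal93} M.~Talagrand, ``Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem,'' \emph{Geom. Funct. Anal.}, vol.~3, 1993.
\bibitem{Wei} V.~K. Wei, ``Generalized Hamming weights for linear codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~37, 1991.
\bibitem{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart, \emph{Concentration Inequalities}. Oxford Univ. Press, 2013.
\end{thebibliography}

\end{document}
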